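\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\dbar}{\overline\partial}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Stein domains with Levi-flat boundaries]
{Non-existence of Stein domains with Levi-flat boundaries in projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a domain with smooth Levi-flat boundary in a projective manifold of dimension $n\ge 3$ is never Stein, and is not even $(n-2)$-complete. Nothing is assumed about its Diederich-Forn{\ae}ss index, about curvature, or about the other side of the boundary. The bounds $3$ and $n-2$ are sharp, and the result fails in general compact complex manifolds.
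\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A smooth real hypersurface in a complex manifold is Levi-flat if it is foliated by complex hypersurfaces. Throughout the paper, smooth means $C^\infty$, and domains are connected and have non-empty boundary. A bounded domain with Levi-flat boundary can be Stein. Ohsawa \cite{Ohsawa82} found an example in the product of $\CP^1$ and an elliptic curve. Further examples in compact surfaces are provided by the disc bundles of Diederich and Ohsawa \cite{DO85} and by a construction of Nemirovskii \cite{Nemirovski99}.

Such domains have been ruled out under several kinds of additional hypotheses. Fu and Shaw \cite{FS16}, and independently Adachi and Brinkschulte \cite{AB15}, excluded those whose Diederich-Forn{\ae}ss index exceeds $1/n$, where $n$ is the dimension. In $\CP^n$, $n\ge3$, there are no closed Levi-flat hypersurfaces at all, by the work of Lins Neto \cite{Lins99} in the real-analytic case and of Siu \cite{Siu00} in the smooth case (see also \cite{NW03, CS07}). The closest result to ours is due to Ohsawa \cite{Ohsawa07}: in a compact K\"ahler manifold of dimension at least three, a real-analytic Levi-flat hypersurface cannot have Stein complement. Here Steinness is required on both sides of the hypersurface.

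We show that in a projective manifold none of these hypotheses is needed. Recall that an $n$-dimensional complex manifold is \emph{$q$-complete} if it has a smooth exhaustion function whose complex Hessian has at least $n-q+1$ positive eigenvalues at every point. The $1$-complete manifolds are the Stein manifolds.

\begin{theorem}\label{th:main}
Let $X$ be a projective manifold of dimension $n\ge3$, and let $\Omega\subset X$ be a domain with smooth Levi-flat boundary. Then $\Omega$ is not $(n-2)$-complete.
\end{theorem}

For Stein domains this reads as follows.

\begin{corollary}\label{co:main}
Every Stein domain with smooth boundary in a projective manifold of dimension at least three has a boundary point at which the Levi form does not vanish.
\end{corollary}

Ohsawa's example $\Omega_0$ shows that the corollary fails for $n=2$. The domain $\Omega_0\times\CP^{n-2}$ is $(n-1)$-complete, so the theorem is sharp in every dimension. Some hypothesis on $X$ is also necessary, as Nemirovskii's construction shows. Let $L$ be an ample line bundle on a projective manifold $B$, and let $s$ be a section with smooth zero divisor. In the compact non-K\"ahler manifold $(L\setminus0)/2^{\Z}$, the domain $\{v;\ \im(s/v)>0\}$ has smooth Levi-flat boundary. It is Stein, being the product of $B\setminus\{s=0\}$ and an annulus. For non-projective compact K\"ahler manifolds we obtain only the two-sided statement, namely Ohsawa's theorem for smooth boundaries (Theorem~\ref{th:kahler}).

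The proof of Theorem~\ref{th:main} is by contradiction and has three steps. In Section~\ref{sec:cr}, we show that the Levi foliation extends holomorphically to a neighborhood of $b\Omega$. It then extends to $\Omega$, with singularities in codimension at least three. In Section~\ref{sec:metric}, we solve a Liouville equation with infinite boundary values, and deduce that the foliation is given by a multi-valued holomorphic map to the upper half plane, with monodromy in $\PSL_2(\R)$. In Section~\ref{sec:proof}, we extend the monodromy to a quasi-projective manifold, where it admits an equivariant pluriharmonic map. The distance between the two maps is an exhaustion function of $\Omega$ which is too degenerate for $\Omega$ to be $(n-2)$-complete.

Several earlier ideas enter the argument. The link between the normal bundle and the convexity of the complement is due to Brunella \cite{Brunella08}. Lemma~\ref{lm:mean} is the higher-dimensional form of a consequence of \cite{DK07} used for surfaces by Deroin and Dupont \cite{DD16} and by Canales \cite{Canales17}. Proposition~\ref{prop:cr} is modeled on the convergence of formal objects along submanifolds with positive normal bundle (see \cite{Hirschowitz81}). Section~\ref{sec:metric} combines Bott's vanishing argument \cite{BB72} with a scalar version, on a domain with boundary, of Simpson's Chern number inequality \cite{Simpson88}; compare also Touzet \cite{Touzet13}. Harmonic maps were used to construct exhaustion functions in \cite{DO85}, and our treatment of affine monodromy is close to \cite{Canales17, ABB23}. Non-existence results under positivity assumptions on the normal bundle can be found in \cite{Brunella08, Brinkschulte19, BI20, AB23}.

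\section{Holomorphic extension of CR maps}\label{sec:cr}

Let $(X,\omega)$ be a K\"ahler manifold of dimension $n\ge2$, and let $\Omega\subset\subset X$ be a domain with smooth Levi-flat boundary $M$. Let $N$ be the line bundle on $M$ whose restriction to each leaf is the holomorphic normal bundle of that leaf. Let $\Delta_L$ be the operator $\tr_\omega i\p\dbar$ along the leaves. Since the leaves are K\"ahler, it is a constant multiple of their Laplace-Beltrami operator.

Given a smooth hermitian metric on $N$ and a local holomorphic frame $\nu$ of $N$ along a leaf, we set
\[
\kappa=-\Delta_L\log|\nu|.
\]
This is a smooth function on $M$, independent of $\nu$, which we call the \emph{mean curvature} of the metric. The mean curvatures of two metrics differ by $\Delta_L\psi$ for some $\psi\in C^\infty(M)$. Hence, by the maximum principle, $N$ cannot carry both a metric with $\kappa>0$ and a metric with $\kappa\equiv0$. The same is true on a finite cover of $M$.

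A probability measure $m$ on $M$ is \emph{harmonic} if $\int\Delta_L\psi\,dm=0$ for all $\psi\in C^\infty(M)$. We use the following theorem of Deroin and Kleptsyn \cite{DK07}. Suppose that a smooth codimension-one foliation of a compact manifold has no invariant transverse measure. Then it has finitely many minimal sets, and each carries a unique harmonic probability measure. These measures have negative Lyapunov exponents, and every harmonic probability measure is a convex combination of them.

\begin{lemma}\label{lm:mean}
If the Levi foliation of $M$ has no invariant transverse measure, then $N$ has a smooth hermitian metric with positive mean curvature.
\end{lemma}

\begin{proof}
In suitable local holomorphic coordinates $(z,\tau)\in\C^{n-1}\times\C$, the plaques are graphs
\begin{equation}\label{eq:plaques}
\tau=f(z,s),\qquad s\in\R,
\end{equation}
where $f$ is smooth, and holomorphic in $z$. The frame $(\p f/\p s)\,\p/\p\tau$ of $N$ is holomorphic along the leaves and invariant under the linearized holonomy. Thus, for any metric on $N$, the Lyapunov exponent of a harmonic measure $m$ is a positive multiple of $-\int\kappa\,dm$. It follows that $\int\kappa\,dm>0$ for every harmonic probability measure.

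If $\kappa+\Delta_LC^\infty(M)$ did not meet the open cone of positive functions in $C(M)$, the Hahn-Banach theorem would give a harmonic probability measure with $\int\kappa\,dm\le0$. Hence $\kappa+\Delta_L\psi>0$ for some $\psi$, and we multiply the norm by $e^{-\psi}$.
\end{proof}

\begin{proposition}\label{prop:cr}
Suppose $N$ has a metric with positive mean curvature. Then every smooth CR map $g$ from $M$ to a complex manifold $Y$ extends holomorphically to a neighborhood of $M$.
\end{proposition}

\begin{proof}
Cover $M$ by finitely many charts as in \eqref{eq:plaques}, each of which is mapped by $g$ into a compact part of a coordinate chart of $Y$. For $p\in M$, choose a chart containing a ball of fixed radius about $p$, and replace $(z,\tau)$ by $(z-z(p),\,\tau-f(z,s(p)))$. We obtain holomorphic coordinates $(z,t)$ centered at $p$, in which the plaque through $p$ is $\{t=0\}$. Fix $a>0$ so that all these coordinates are defined for $|z|,|t|\le3a$. The changes of coordinates used below, in $X$ and in $Y$, are defined on balls of a fixed radius and have uniformly bounded derivatives. Let $\lambda_p(z)$ be the norm of $\p/\p t$ in $N$ at $(z,0)$. The functions $\log\lambda_p$ are uniformly bounded in $C^1$.

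Locally, $g$ has a smooth extension $\tilde g$ such that $\dbar\tilde g$ vanishes to infinite order on $M$. The Taylor series of $\tilde g$ at a point of $M$ contains only holomorphic monomials and is determined by $g$. In the coordinates attached to $p$, set
\[
g_{p,j}(z)=\frac1{j!}\frac{\p^j\tilde g}{\p t^j}(z,0).
\]
These vector-valued functions are holomorphic. For $j\ge1$, define the finite numbers
\[
m_j=\sup_{p\in M}\ \sup_{|z|\le a}\frac{|g_{p,j}(z)|}{\lambda_p(z)^j},\qquad
m_j^+=\sup_{p\in M}\ \sup_{|z|\le 2a}\frac{|g_{p,j}(z)|}{\lambda_p(z)^j}.
\]
Since $\kappa>0$, there is a constant $c>0$ such that
\[
\log|g_{p,j}(z)|-j\log\lambda_p(z)-cj|z-z_0|^2/a^2
\]
is subharmonic for $\Delta_L$, for all $p$, $j$ and $|z_0|\le a$. The maximum principle on $|z-z_0|\le a$ gives
\begin{equation}\label{eq:gain}
m_j\le e^{-cj}m_j^+.
\end{equation}

We now bound $m_j^+$ by a change of coordinates. Fix a small $\eps>0$ and set $S_k(r)=\sum_{j=1}^km_jr^j$. The constants $C$ below do not depend on $p$, $j$, $k$, $r$ or $\eps$. Suppose that $r$ is small compared with $a$ and $\eps$, and that $S_k(r)\le\eps$.

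Let $p\in M$ and $|z|\le2a$, and let $p'\in M$ be the point $(z,0)$. Denote by $(z',t')$ the coordinates of the point $(z,t)$ in the chart attached to $p'$. Then
\[
|z'|\le C|t|,\qquad \lambda_{p'}(z')|t'|\le(1+C|t|)\lambda_p(z)|t|.
\]
On the disc $\lambda_p(z)|t|\le r/(1+Cr)$ we therefore have $|z'|\le a$ and $\lambda_{p'}(z')|t'|\le r$. On this disc, the holomorphic function
\[
t\longmapsto\sum_{j=0}^kg_{p',j}(z')\,t'^{\,j}
\]
differs from its value at $0$ by at most $S_k(r)+Cr\le2\eps$. Transfer it to the chart of $Y$ attached to $p$. The resulting function differs from its value at $0$ by at most $C\eps$, and its Taylor coefficients of order $j\le k$ are the $g_{p,j}(z)$. Cauchy's inequalities and \eqref{eq:gain} yield
\begin{equation}\label{eq:loss}
m_jr^j\le C\eps\,e^{-cj}(1+Cr)^j,\qquad 1\le j\le k.
\end{equation}

Choose $j_0$ with $C\sum_{j>j_0}e^{-cj/2}\le1/4$. Then choose $r_0>0$ so small that the above argument applies for $r\le r_0$, that $1+Cr_0\le e^{c/2}$, and that $S_{j_0}(r_0)\le\eps/4$. By \eqref{eq:loss}, for every $k$ and every $r\le r_0$,
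\[
S_k(r)\le\eps\quad\Longrightarrow\quad S_k(r)\le\eps/2 .
\]
Since $S_k$ is continuous and $S_k(0)=0$, we conclude that $S_k(r_0)\le\eps$ for all $k$.

Consequently, in a fixed coordinate system $\zeta$, the Taylor series
\[
G(p,\zeta)=\sum_\alpha\frac{\p^\alpha\tilde g(p)}{\alpha!}(\zeta-p)^\alpha,\qquad p\in M,
\]
converge on balls of a fixed radius and are uniformly bounded there. We may then differentiate term by term with respect to $p$ along $M$, and the differentiated series telescopes to zero. Thus $G(p,\cdot)$ is locally independent of $p$. As $G(p,p)=g(p)$, it is a local holomorphic extension of $g$. Such extensions are unique, so they patch together near $M$.
\end{proof}

Suppose that the Levi foliation is the restriction of a non-singular holomorphic foliation defined near $M$. Locally, $M$ is then the preimage of a smooth arc under a holomorphic submersion to $\C$. Composing with a Riemann map of one side of the arc, we obtain a first integral $w$ which is holomorphic on the $\Omega$-side of $M$, is smooth up to $M$, and satisfies $dw\ne0$. Moreover, $y=\im w$ is positive in $\Omega$ and vanishes on $M$. We call $w$ a \emph{boundary coordinate}. The same construction applies on the other side of $M$.

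We will use a theorem of Andreotti \cite{Andreotti63}. Suppose a connected $n$-dimensional complex manifold contains a non-empty, relatively compact, smoothly bounded open set whose Levi form has a negative eigenvalue at every boundary point. Then its field of meromorphic functions is finitely generated over $\C$, of transcendence degree at most $n$.

\begin{corollary}\label{co:extension}
Suppose the Levi foliation of $M$ has no invariant transverse measure. Then it extends to a non-singular holomorphic foliation near $M$. For every connected open neighborhood $W$ of $M$, the field $\mathcal M(W)$ of meromorphic functions is finitely generated, of transcendence degree at most $n$.
\end{corollary}

\begin{proof}
The conormal lines of the leaves define a smooth CR map from $M$ to the bundle of lines in $T^*X$. By Lemma~\ref{lm:mean} and Proposition~\ref{prop:cr}, it extends to a holomorphic section of this bundle near $M$. Let $\theta$ be a local holomorphic one-form spanning that section. An integral hypersurface of $\theta$ passes through each point of $M$. So $\theta\wedge d\theta$ vanishes on $M$, and hence identically.

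Let $\delta$ be a smooth defining function of $M$ such that $\nu\mapsto2|\p\delta(\nu)|$ is the metric of Lemma~\ref{lm:mean}. On either side of $M$, write $|\delta|=\lambda y$ in terms of a boundary coordinate. Then $\lambda$ is smooth up to $M$, and $-\Delta_L\log\lambda=\kappa$ on $M$. As $y$ is pluriharmonic,
\[
i\p\dbar(-\log|\delta|)=\frac{i\p y\wedge\dbar y}{y^2}-i\p\dbar\log\lambda\ge-i\p\dbar\log\lambda .
\]
The complex tangent spaces of $\{|\delta|=\eps\}$ tend to those of $M$ as $\eps\to0$, so the right-hand side has positive trace on them for small $\eps$. Therefore the Levi form of $\{|\delta|<\eps\}$ has a negative eigenvalue at every boundary point, and Andreotti's theorem applies.
\end{proof}

\section{The transverse Poincar\'e metric}\label{sec:metric}

We keep the assumptions on $X$, $\Omega$ and $M$ from the beginning of Section~\ref{sec:cr}. Let $\HH$ be the upper half plane. We regard the universal cover $\widetilde\Omega$ as the interior of the universal cover of $\ov\Omega$.

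\begin{theorem}\label{th:hyperbolic}
Let $\theta$ be an integrable holomorphic one-form with values in a line bundle $N$, defined near $\ov\Omega$. Suppose that its zero set $Z$ has codimension at least three and does not meet $M$, and that $\theta$ defines the Levi foliation along $M$. Then there exist a representation $\mu\colon\pi_1(\Omega)\to\PSL_2(\R)$ and a $\mu$-equivariant holomorphic first integral $\varphi\colon\widetilde\Omega\to\HH$ of $\theta$. As a map to $\CP^1$, $\varphi$ is smooth up to the boundary, where it takes values in $\R\cup\{\infty\}$ and has non-vanishing differential.
\end{theorem}

By Malgrange's theorem \cite{Malgrange76}, a germ of integrable holomorphic one-form whose zero set has codimension at least three is a unit times an exact form. So near each point of $\Omega$ we can write
\[
\theta=dw\otimes e,
\]
with $w$ holomorphic and $e$ a holomorphic frame of $N$. Near $M$ we take $w$ to be a boundary coordinate. If $g$ is the ratio of two such frames, then $dg\wedge dw=0$. Since $dw$ does not vanish in codimension one, $d\log g$ is a holomorphic multiple of $dw$.

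For a hermitian metric $h$ on $N|_\Omega$, let $r=\log|e|_h^2$. The forms
\[
\Theta=i\p\dbar r,\qquad \varpi=e^r\,i\,dw\wedge d\ov w
\]
are globally defined on $\Omega$. They coincide when $r=-\log(2y^2)$, and we look for a metric for which they coincide everywhere.

We start from an approximate solution. Cover $\ov\Omega$ by finitely many charts as above, each either relatively compact in $\Omega$ or equipped with a boundary coordinate $w_\alpha$. Define local metrics $h_\alpha$ by $|e_\alpha|^2=1$ in the first case and by $|e_\alpha|^2=1/(2y_\alpha^2)$ in the second. Let $r_\alpha$ be their weights in a given frame $e$. By the reflection principle, two boundary coordinates are related near $M$ by $w_\beta=F(w_\alpha)$, where $F$ is holomorphic, and real and increasing on the real axis. Since
\[
\im F(x+iy)=y\,|F'(x+iy)|\,(1+O(y^2)),
\]
the difference $r_\alpha-r_\beta$ is $y_\alpha^2$ times a function smooth up to $M$.

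Let $\{\rho_\alpha\}$ be a smooth partition of unity on $\ov\Omega$ subordinate to the cover. Let $h_0$ be the metric with weight $r_0=\sum\rho_\alpha r_\alpha$, and let $\Theta_0$, $\varpi_0$ be its associated forms. In a boundary coordinate,
\begin{equation}\label{eq:r0}
r_0=-\log(2y^2)+y^2b,
\end{equation}
with $b$ smooth up to $M$. In particular, $\varpi_0-\Theta_0$ is smooth on $\ov\Omega$. We fix a smooth defining function $\delta$ of $M$ which is positive on $\Omega$.

\begin{lemma}\label{lm:liouville}
There is a function $v\in C^\infty(\Omega)$ such that the metric $h=e^vh_0$ satisfies $\tr_\omega(\Theta-\varpi)=0$, and
\begin{equation}\label{eq:v}
|\nabla^jv|\le C\delta^{7/4-j},\qquad j=0,1,2.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Delta=\tr_\omega i\p\dbar$ and $|\p\delta|^2=\tr_\omega(i\p\delta\wedge\dbar\delta)$. The equation to be solved is
\begin{equation}\label{eq:liouville}
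\Delta v=a(e^v-1)+f,
\end{equation}
where $a=\tr_\omega\varpi_0\ge0$ and $f=\tr_\omega(\varpi_0-\Theta_0)\in C^\infty(\ov\Omega)$. Let $v_1\in C^\infty(\ov\Omega)$ solve $\Delta v_1=-\sup|f|$ with $v_1=0$ on $M$. Then $v_1\ge0$ is a supersolution of \eqref{eq:liouville} and $-v_1$ is a subsolution. Solving on an exhausting sequence of subdomains and passing to the limit by interior estimates, we obtain a smooth solution with $|v|\le v_1\le C\delta$.

Now write \eqref{eq:liouville} as $(\Delta-\tilde a)v=f$, with $\tilde a=a(e^v-1)/v$. By \eqref{eq:r0}, we have $\tilde a=(2+O(\delta))|\p\delta|^2\delta^{-2}$ near $M$. Hence
\[
(\Delta-\tilde a)\,\delta^{7/4}=\Big(\frac{21}{16}-2+O(\delta)\Big)|\p\delta|^2\,\delta^{-1/4}.
\]
As $f$ is bounded and $v\to0$ at $M$, the maximum principle on a thin collar gives $|v|\le C\delta^{7/4}$. Finally, rescale a ball of radius comparable to $\delta$ to unit size. The coefficient $a$ becomes bounded in $C^1$, and $f$ becomes $O(\delta^2)$ in $C^1$. The interior elliptic estimates then give \eqref{eq:v}.
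\end{proof}

Let $\chi=\chi_0(\delta/\eps)$, where $0\le\chi_0\le1$ is smooth, vanishes on $(-\infty,1]$, and equals $1$ on $[2,\infty)$.

\begin{lemma}\label{lm:limits}
For the metric of Lemma~\ref{lm:liouville},
\[
\lim_{\eps\to0}\int_\Omega\chi\,\Theta^2\wedge\omega^{n-2}=0
\quad\text{and}\quad
\lim_{\eps\to0}\int_\Omega\chi\,i\p\dbar\varpi\wedge\omega^{n-2}=0.
\]
\end{lemma}

\begin{proof}
We omit the closed factor $\omega^{n-2}$ from the integrals. The derivatives of $\chi$ are supported in a shell of volume $O(\eps)$, on which $d\chi=O(\eps^{-1})$ and $\p\dbar\chi=O(\eps^{-2})$. Write $\delta=\lambda y$ in a boundary coordinate. Modulo $dw$ and $d\ov w$, we have $d\delta\equiv y\,d\lambda$ and $\p\dbar\delta\equiv y\,\p\dbar\lambda$. Therefore
\begin{equation}\label{eq:cutoff}
d\chi\wedge dw\wedge d\ov w=O(1),\qquad \p\dbar\chi\wedge dw\wedge d\ov w=O(1).
\end{equation}
Both $\Theta_0$ and $\varpi_0$ are equal to $i\,dw\wedge d\ov w/(2y^2)+O(1)$. Hence
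\begin{equation}\label{eq:cutoff2}
d\chi\wedge\Theta_0,\quad \p\dbar\chi\wedge\Theta_0,\quad \p\dbar\chi\wedge\varpi_0
\quad\text{are all } O(\eps^{-2}).
\end{equation}

Each $\p r_\alpha$ is a smooth multiple of $dw$, even at points of $Z$. Thus
\[
\p r_0=k\,dw+\beta,\qquad \beta=\sum r_\alpha\,\p\rho_\alpha,
\]
with $k$ smooth. Since $\sum\p\rho_\alpha=0$, the form $\beta$ is globally defined, and it is $\delta^2$ times a form smooth on $\ov\Omega$. We have $\Theta_0+i\,d\beta=-i\,dk\wedge dw$, and the square of this form is zero. It follows that
\[
\Theta_0^2=d\big(\beta\wedge(d\beta-2i\Theta_0)\big).
\]
Stokes' theorem and \eqref{eq:cutoff2} now give $\int\chi\,\Theta_0^2=O(\eps)$. Furthermore, by \eqref{eq:v} and \eqref{eq:cutoff2},
\[
\int\chi\,(\Theta^2-\Theta_0^2)=\int v\,i\p\dbar\chi\wedge(2\Theta_0+i\p\dbar v)
=O\big(\eps\cdot\eps^{7/4}\cdot\eps^{-9/4}\big)=O(\eps^{1/2}).
\]
This proves the first assertion.

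For the second, we write
\[
\int\chi\,i\p\dbar\varpi=\int(e^v-1)\,i\p\dbar\chi\wedge\varpi_0+\int\chi\,i\p\dbar\varpi_0 .
\]
The first term on the right is $O(\eps^{3/4})$, by \eqref{eq:v} and \eqref{eq:cutoff2}. By \eqref{eq:r0}, the form $\dbar\varpi_0=y^2\,\dbar b\wedge\varpi_0$ is the product of a bounded form with $dw\wedge d\ov w$. So the second term is $O(\eps)$, by Stokes' theorem and \eqref{eq:cutoff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:hyperbolic}]
We have $\varpi^2=0$ and $i\p\dbar\varpi=(\Theta+i\p r\wedge\dbar r)\wedge\varpi$. Therefore
\begin{equation}\label{eq:key}
-(\Theta-\varpi)^2+2\,i\p r\wedge\dbar r\wedge\varpi=2\,i\p\dbar\varpi-\Theta^2 .
\end{equation}
Multiply this identity by $\chi\,\omega^{n-2}$ and integrate. The real $(1,1)$-form $\Theta-\varpi$ has trace zero, so $-(\Theta-\varpi)^2\wedge\omega^{n-2}$ is a positive multiple of $|\Theta-\varpi|^2\omega^n$. The second term on the left is also non-negative. The integral of the right-hand side tends to zero by Lemma~\ref{lm:limits}. We conclude that
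\[
\Theta=\varpi\qquad\text{and}\qquad\p r\wedge dw=0 .
\]

Thus, outside $Z$, $r$ is locally a function of $w$ alone, and $r_{w\ov w}=e^r$. In other words, the metric $2e^r|dw|^2$ has curvature $-1$. It is then locally the pull-back of the Poincar\'e metric of $\HH$ by a holomorphic function of $w$, which is unique up to $\PSL_2(\R)$. Since $\widetilde\Omega$ remains simply connected when the preimage of $Z$ is removed, analytic continuation yields $\varphi$ and $\mu$. By the Riemann extension theorem and the maximum principle, $\varphi$ extends across that preimage as a map to $\HH$.

It remains to study $\varphi$ at the boundary. There it is a function of a boundary coordinate $w$, defined on a half disc. Write $r=-\log(2y^2)+u$. By \eqref{eq:r0} and \eqref{eq:v}, the Schwarzian derivative of $\varphi$ satisfies
\[
S=r_{ww}-\tfrac12r_w^2=u_{ww}-\tfrac12u_w^2-\frac{i\,u_w}{y}=O(y^{-1/4}).
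\]
We can write $\varphi=\psi_1/\psi_2$, where $\psi_1$, $\psi_2$ are solutions of $\psi''+\frac12S\psi=0$ with Wronskian $1$. Gronwall's inequality on vertical segments shows that $\psi_j$ and $\psi_j'$ are locally bounded up to the real axis. Then $\psi_j''=O(y^{-1/4})$, so $\psi_j$ is $C^1$ up to the axis by the Hardy-Littlewood lemma.

Hence $\varphi$ extends to the axis as a $C^1$ map to $\CP^1$ with non-zero derivative. Its boundary values cannot lie in $\HH$, because $e^r\to\infty$. They therefore lie in $\R\cup\{\infty\}$, and $\varphi$ extends holomorphically in $w$ across the axis by reflection. Since $w$ is smooth up to $M$, the theorem follows.
\end{proof}

\section{Non-existence of Stein domains with Levi-flat boundaries}\label{sec:proof}

We first collect the facts about an $(n-2)$-complete manifold $\Omega$ that will be used. By Morse theory, $\Omega$ has the homotopy type of a complex of dimension at most $2n-3$. By the maximum principle, its compact analytic subsets have dimension at most $n-3$. By the vanishing theorem of Andreotti and Grauert \cite{AG62} and Serre duality, $H^1_c(\Omega,A)=0$ for every holomorphic line bundle $A$.

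We also need two results on a quasi-projective manifold $X_0$. The first is a consequence of Deligne's mixed Hodge theory \cite{Deligne71}: every class in $H^1(X_0,\R)$ is represented by the real part of a closed holomorphic one-form on $X_0$. The second is the following lemma, in which $\HH^3$ is the real hyperbolic space of dimension three.

\begin{lemma}\label{lm:harmonic}
Let $\mu\colon\pi_1(X_0)\to\PSL_2(\C)$ be a representation with no finite orbit in $\CP^1$. Then there is a $\mu$-equivariant pluriharmonic map $s\colon\widetilde X_0\to\HH^3$. At every point, the kernel of $ds$ on $T^{1,0}$ has codimension at most one.
\end{lemma}

\begin{proof}
We use the theorem of Jost and Zuo \cite{JZ97}, in the form given by Mochizuki \cite[Chapter~25]{Mochizuki07}: an irreducible flat bundle on $X_0$ has a tame, pure imaginary pluriharmonic metric, which is unique up to a constant factor.

The image of $\mu$ is Zariski dense, so its adjoint representation in $\mathrm{SO}_3(\C)$ is irreducible. Normalize the pluriharmonic metric of this representation to have determinant one. By uniqueness, it equals its dual under the invariant quadratic form. It therefore takes values in the totally geodesic subspace $\mathrm{SO}_3(\C)/\mathrm{SO}(3)=\HH^3$. The restriction of $ds$ to $T^{1,0}$ is the Higgs field. Its values at a point are commuting elements of $\mathfrak{sl}_2(\C)$, and so are proportional.
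\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that $\Omega$ has a smooth exhaustion function $\psi$ whose complex Hessian has at least three positive eigenvalues everywhere. Let $M=b\Omega$, and let $\omega$ be a K\"ahler form on $X$. Let $W$ be a thin tubular neighborhood of $M$, to be shrunk when necessary. The open set $U=\Omega\cup W$ has the homotopy type of $\Omega$.

\medskip
\noindent\emph{Step 1. Extension of the foliation to $\Omega$.}
Since $H^1(\ov\Omega,M)\cong H_{2n-1}(\Omega)=0$, the boundary $M$ is connected. Since $H^{2n-2}(U,\R)=0$, the form $\omega^{n-1}$ is exact on $U$. An invariant transverse measure would define a closed current supported in $M$ and positive on $\omega^{n-1}$, which is impossible. In particular, $M$ has no compact leaf, and the results of Section~\ref{sec:cr} apply.

By Corollary~\ref{co:extension}, the Levi foliation extends holomorphically to $W$, and $\mathcal M(W)$ is a finite extension of the field $\C(X)$ of rational functions. Every $f\in\mathcal M(W)$ thus satisfies an equation
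\[
a_df^d+\dots+a_1f+a_0=0,\qquad a_d\not\equiv0,
\]
where the $a_j$ are holomorphic sections of a line bundle $A$ on $X$. The section $a_df$ is locally integral over the holomorphic functions, so it is holomorphic on $W$. As $H^1_c(\Omega,A)=0$ and $W\cap\Omega$ is connected, it extends holomorphically to $U$. Hence $\mathcal M(W)=\mathcal M(U)$.

Choose rational functions $z_1,\dots,z_n$ on $X$ with generically independent differentials. After reordering them, the foliation on $W$ is given by a form $dz_1+\sum_{j\ge2}f_j\,dz_j$ with $f_j\in\mathcal M(W)$. This form extends to an integrable meromorphic form on $U$. Removing its divisor, we obtain a holomorphic one-form $\theta$ with values in a line bundle. Its zero set does not meet $W$, so it is a compact analytic subset of $\Omega$ and has codimension at least three.

Theorem~\ref{th:hyperbolic} now gives $\mu\colon\pi_1(U)\to\PSL_2(\R)$ and $\varphi$. We view $\varphi$ as a section over $\ov\Omega$ of the flat $\CP^1$-bundle on $U$ associated with $\mu$. Its restriction to $M$ is a smooth CR map into the total space of this bundle. By Proposition~\ref{prop:cr} and boundary uniqueness, after shrinking $W$, it extends to an equivariant holomorphic map
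\[
\varphi\colon\widetilde U\to\CP^1,
\]
which is a submersion over $M$.

\medskip
\noindent\emph{Step 2. Extension of the monodromy.}
We construct a quasi-projective manifold $X_0\supset U$ and a representation $\mu_0\colon\pi_1(X_0)\to\PSL_2(\C)$ that induces $\mu$.

Let $X'\to X$ be the normalization of $X$ in the finite extension $\mathcal M(U)$ of $\C(X)$. The functions in $\mathcal M(U)$ define a meromorphic section of $X'\to X$ over $U$. It is holomorphic, because $X'\to X$ is finite and $U$ is smooth. It is an open embedding, because $X'$ is locally irreducible of dimension $n$. Resolving the singularities of $X'$ does not affect $U$. We may thus replace $X$ by this resolution, and assume that every meromorphic function on $U$ is rational.

Let $V$ be a rational vector field on $X$ with $\theta(V)\not\equiv0$. For a generic $x\in\widetilde U$, let $\Phi(x)\in\PSL_2(\C)$ be the M\"obius transformation that agrees to second order at $\tau=0$ with $\tau\mapsto\varphi(\exp(\tau V)x)$. Then $\Phi(\gamma x)=\mu(\gamma)\Phi(x)$ for $\gamma\in\pi_1(U)$. The coefficients of
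\[
\eta=\Phi^{-1}d\Phi
\]
are rational expressions in $\varphi$, $V$ and their derivatives. So $\eta$ descends to a meromorphic $\mathfrak{sl}_2(\C)$-valued form on $U$, with $d\eta+\eta\wedge\eta=0$. It is therefore rational.

Let $D\subset X$ be the polar divisor of $\eta$. The monodromy of $\eta$ is a representation of $\pi_1(X\setminus D)$ in $\PSL_2(\C)$, which on $\pi_1(U\setminus D)$ is induced by $\mu$. If a component of $D$ meets $U$, a meridian around it is conjugate to a loop that is contractible in $U$, and so has trivial monodromy. Let $X_0$ be the complement of those components of $D$ that do not meet $U$. The monodromy descends to the required representation $\mu_0$ of $\pi_1(X_0)$.

\medskip
\noindent\emph{Step 3. The representation $\mu_0$ has no finite orbit in $\CP^1$.}
Suppose it has one. On a finite unramified cover $X_1$ of $X_0$, which is again quasi-projective, the monodromy then fixes a point. In this step we use a coordinate on $\CP^1$ in which that point is $\infty$. Thus
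\[
\mu_0(\gamma)\zeta=a(\gamma)\zeta+b(\gamma),\qquad\gamma\in\pi_1(X_1).
\]
Let $M_1$ be the preimage of $M$ in $X_1$. The set $\{\varphi=\infty\}$ is well defined and closed in $M_1$, and near each of its points it is a single plaque. It is empty, because there are no compact leaves.

By Deligne's theorem, there is a pluriharmonic function $H$ on $\widetilde X_1$ with $H\circ\gamma=H+\log|a(\gamma)|$. The formula
\[
|\nu|=e^{-H}|d\varphi(\nu)|
\]
defines a smooth metric on the normal bundle over $M_1$, whose mean curvature is zero. This is incompatible with Lemma~\ref{lm:mean}.

\medskip
\noindent\emph{Step 4. A degenerate exhaustion function.}
By Step 3, Lemma~\ref{lm:harmonic} applies to $\mu_0$. It gives a $\mu$-equivariant pluriharmonic map $s\colon\widetilde U\to\HH^3$. Identify $\HH$ equivariantly with the totally geodesic plane in $\HH^3$ preserved by $\PSL_2(\R)$, and set
\[
u=\cosh\dist_{\HH^3}(s,\varphi).
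\]
This is a single-valued smooth function on $\Omega$. Near a point of $M$, a branch of $s$ stays in a compact subset of $\HH^3$, while the corresponding branch of $\varphi$ tends to the boundary of $\HH$. Hence $u$ is an exhaustion function. Choose a smooth function $F$ on $\R$ growing so fast that $\psi-F(u)\to-\infty$ at $M$. Let $x\in\Omega$ be a point where $\psi-F(u)$ attains its maximum.

By Lemma~\ref{lm:harmonic}, the subspace
\[
E=\{\xi\in T^{1,0}_x\Omega;\ \ ds(\xi)=0,\ d\varphi(\xi)=0\}
\]
has codimension at most two. The map $P=(s,\varphi)$ into $\HH^3\times\HH$ is pluriharmonic, that is, $\nabla dP(\xi,\ov\xi)=0$ for every $(1,0)$-vector $\xi$. Write $F(u)=G\circ P$, with $G$ smooth on $\HH^3\times\HH$. For $\xi\in E$ we obtain
\[
\p\dbar\psi(\xi,\ov\xi)\le\p\dbar(G\circ P)(\xi,\ov\xi)
=\nabla dG\big(dP(\xi),dP(\ov\xi)\big)+dG\big(\nabla dP(\xi,\ov\xi)\big)=0 .
\]
So the complex Hessian of $\psi$ has at most two positive eigenvalues at $x$. This contradiction proves Theorem~\ref{th:main}.
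\end{proof}

A Stein manifold of dimension $n\ge3$ is $(n-2)$-complete, which gives Corollary~\ref{co:main}. When both sides of the hypersurface are Stein, Section~\ref{sec:cr} suffices and projectivity is not needed.

\begin{theorem}\label{th:kahler}
Let $\Omega$ be a domain with smooth Levi-flat boundary in a compact K\"ahler manifold $X$ of dimension $n\ge3$. Then $\Omega$ and $X\setminus\ov\Omega$ are not both Stein.
\end{theorem}

\begin{proof}
Suppose they are, and let $M=b\Omega$. As in Step 1, there is no invariant transverse measure, so the Levi foliation extends holomorphically near $M$. By the Hartogs extension theorem for meromorphic functions on Stein manifolds, it extends to a singular foliation of $X$. Its normal bundle $N$ is a line bundle on $X$ which is topologically trivial on $M$. Since
\[
H^2(X,M;\R)\cong H_{2n-2}(X\setminus M;\R)=0,
\]
the real Chern class of $N$ vanishes. By the $\p\dbar$-lemma, $N$ has a flat hermitian metric. This is incompatible with Lemma~\ref{lm:mean}.
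\end{proof}

\end{document}
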